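\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\bd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\mass}{\mathbf M}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\title{Infinite existence of minimal hypersurfaces in integral homology classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

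\begin{document}

\begin{abstract}
Let $M^{n+1}$ be a closed oriented Riemannian manifold with $3\le n+1\le 7$. With no assumption on the metric, we prove that every nonzero class in $H_n(M;\mb Z)$ has infinitely many embedded minimal realizations with connected complement. In particular, every fibered class contains infinitely many connected minimal hypersurfaces. These results follow from a strengthening of the mountain pass theorem: two locally area-minimizing hypersurfaces that together bound a domain are separated by infinitely many minimal hypersurfaces. The proof constructs long chains of minimal hypersurfaces in which almost every step sheds exactly one sheet.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivations.}

The min-max theory of Almgren and Pitts \cite{Pi}, together with the regularity theory of Schoen--Simon \cite{SS}, produces a closed embedded minimal hypersurface in every closed Riemannian manifold $M^{n+1}$ with $3\le n+1\le 7$. Yau \cite[Problem 88]{Ya} conjectured that a closed three-manifold always has infinitely many minimal surfaces. In all of the above dimensions, this was proved by Marques--Neves \cite{MN} under the Frankel property, by Irie--Marques--Neves \cite{IMN} for generic metrics (see also \cite{CM,Zh}), and by Song \cite{So} for every metric.

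It is natural to ask which homology classes these hypersurfaces occupy. X.~Li and T.~Wang \cite{LW} recently posed this problem in an equivariant setting. For the trivial group, their Conjecture 1.4 and Question 1.11 amount to the following.

\begin{conjecture}[Li--Wang]\label{conj}
Each class in $H_n(M;\mb Z_2)$ is represented by infinitely many closed embedded minimal hypersurfaces.
\end{conjecture}

\begin{question}[Li--Wang]\label{ques}
If $H_n(M;\mb Z_2)\neq0$, can these hypersurfaces be taken connected?
\end{question}

They showed that Conjecture \ref{conj} holds unless $M$ contains infinitely many connected one-sided minimal hypersurfaces, and they proved the equivariant version of this dichotomy.

When $M$ is oriented, a two-sided hypersurface has a finer invariant, its class in $H_n(M;\mb Z)$. There are two new difficulties in prescribing it. First, the integral cycles in a fixed class form a space with the weak homotopy type of a circle \cite{Al}, so this space has no volume spectrum. Second, mod $2$ min-max theory does not control the integral class, and the hypersurfaces it produces may be one-sided.

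Some existence results are known. Every integral class contains an area minimizer \cite{Fe}. Mountain pass theorems give one further minimal hypersurface between two strictly stable ones \cite{DR,KLS,So2}; see \cite{Ba,Ng} for minimal laminations of tori and their gaps. Song's method yields infinitely many minimal hypersurfaces disjoint from a minimizer, and generically some of them concentrate along it \cite{SZ}. These arguments do not exclude that almost all of those hypersurfaces are null-homologous.

In this paper we prove the integral form of Conjecture \ref{conj} for every nonzero class and every metric.

\subsection{Statement of the main results.}

Let $M^{n+1}$ be closed, connected and oriented. A \emph{minimal realization} of $\alpha\in H_n(M;\mb Z)$ is a cycle $\sum m_i\Sigma_i$ in the class $\alpha$, where the $m_i$ are positive integers and the $\Sigma_i$ are disjoint, connected, closed, embedded, oriented minimal hypersurfaces. We call it \emph{non-separating} if $M\setminus\bigcup\Sigma_i$ is connected. Equivalently, the classes $[\Sigma_i]$ are linearly independent. This condition prevents one from making new realizations by adding null-homologous pieces, and it implies that a realization of $\alpha$ is determined by its support.

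\begin{theorem}\label{main}
Let $(M^{n+1},g)$ be a closed connected oriented Riemannian manifold with $3\le n+1\le 7$. Then every nonzero class in $H_n(M;\mb Z)$ has infinitely many non-separating minimal realizations.
\end{theorem}

Poincar\'e duality identifies $\alpha$ with a homomorphism $\pi_1(M)\to\mb Z$. A condition on this homomorphism gives a positive answer to the integral form of Question \ref{ques}.

\begin{corollary}\label{connected}
Let $(M,g)$ be as above and let $\alpha\in H_n(M;\mb Z)$ be primitive. Suppose that $\alpha:\pi_1(M)\to\mb Z$ does not factor through a surjection onto a free group of rank at least two. Then $\alpha$ contains infinitely many connected, closed, embedded minimal hypersurfaces.
\end{corollary}

Every primitive class contains a connected embedded hypersurface \cite{MP}. Nevertheless, the hypothesis on $\pi_1(M)$ cannot be dropped, as one sees by applying the next result to $(S^1\times S^2)\#(S^1\times S^2)$.

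\begin{proposition}\label{psc}
If a closed oriented three-manifold has positive scalar curvature, then only finitely many classes in $H_2(M;\mb Z)$ contain a connected embedded minimal surface.
\end{proposition}

Theorem \ref{main} is deduced from a result on manifolds with boundary. Let $S\ne S'$ be boundary components of a compact connected Riemannian manifold $P$. An \emph{$(S,S')$-separator} is a closed embedded minimal hypersurface $\Gamma\subset\interior P$ with the following properties: $P\setminus\Gamma$ has exactly two components, one contains $S$ and the other contains $S'$, and each component of $\Gamma$ borders both.

\begin{theorem}\label{sep}
Let $P^{n+1}$ be a compact connected Riemannian manifold with stable minimal boundary, where $3\le n+1\le7$. Let $S\neq S'$ be components of $\bd P$ that are locally area-minimizing in $P$, and assume that no component of $\bd P$ has larger area than $S$. Then there are infinitely many $(S,S')$-separators.
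\end{theorem}

If $\bd P=S\sqcup S'$, the area assumption is only a choice of labels. This is the setting of the mountain pass theorem, whose one hypersurface is thus replaced by infinitely many.

We also obtain new cases of the original conjecture, with no assumption on one-sided hypersurfaces.

\begin{corollary}\label{mod2}
Let $(M,g)$ be as in Theorem \ref{main}. If $b_1(M)>0$, then Conjecture \ref{conj} holds for the mod $2$ reduction of every integral class, zero included. If $H_1(M;\mb Z)$ has no $2$-torsion, then Conjecture \ref{conj} holds for all classes.
\end{corollary}

Here are some situations covered by Corollary \ref{connected}.

\begin{example}
If $\pi_1(M)$ is solvable or $b_1(M)=1$, then $\pi_1(M)$ has no nonabelian free quotient. Thus, for every metric on the torus $T^{n+1}$, each primitive class contains infinitely many connected embedded minimal hypersurfaces.
\end{example}

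\begin{example}
Let $\alpha$ be the class of a connected fiber of a fibration $M\to S^1$. The kernel of $\alpha$ is finitely generated, while a nonabelian free group has no nontrivial finitely generated normal subgroup of infinite index. So $\alpha$ satisfies the hypothesis. For instance, the fiber of a fibered hyperbolic three-manifold is homologous to infinitely many connected embedded minimal surfaces.
\end{example}

\subsection{Further questions}

We do not treat Conjecture \ref{conj} for classes without an integral lift, group actions, or dimensions above seven. The proof also gives no lower bound for the areas. On a flat torus, the connected realizations of a primitive class are parallel flat tori, so some exception is needed in the following question.

\begin{question}
Suppose that $M$ is not foliated by area minimizers in a class $\alpha$ as in Corollary \ref{connected}. Does $\alpha$ contain connected minimal hypersurfaces of arbitrarily large area?
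\end{question}

\begin{question}
Does Theorem \ref{sep} hold without the assumption on the area of $S$?
\end{question}

\subsection{Overview of proof.}

We outline the proof of Theorem \ref{sep}. Let $s$ be the area of $S$. Assume first that $\bd P=S\sqcup S'$ and that any two interior minimal hypersurfaces meet.

Following Song \cite{So}, we attach long cylinders to the boundary. The resulting manifold has $p$-parameter sweepouts of area at most $ps+C$, with $C$ independent of $p$. We run the Allen--Cahn flow on such a sweepout. A Borsuk--Ulam argument, in the spirit of Ky Fan's lemma on alternating chains \cite{Fa}, gives $p+1$ minimal hypersurfaces with multiplicity. Each flows to the next, and the phase adjacent to $S$ changes at every step.

A change of phase leaves a sheet on $S$, so it lowers the interior area by at least $s$. Since only $ps+C$ is available, all but boundedly many steps lose almost exactly $s$. Such a step cannot also leave a sheet on $S'$. Hence one of its two endpoints separates $S$ from $S'$. If there were finitely many separators, the odd multiples of their areas would have to be too evenly spread along the real line. This last step is a variant of Song's arithmetic lemma.

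In general a separator may be accompanied by other components, about which we know nothing. It is then shielded from them by a stable minimal hypersurface $B$. If $B$ has area at most $s$, we cut along it, as in \cite{So,LW}. If $B$ is larger, we cannot cut, because a cylinder over $B$ would spoil the bound $ps+C$. Instead we keep $B$ and record the phase adjacent to $B$ in place of the phase adjacent to $S$. Each step then costs at least the area of $B$, so there are only boundedly many such steps.

\section{Preliminaries}

Throughout, $3\le n+1\le7$. Hypersurfaces are smooth, closed and embedded, and $|\Sigma|$ denotes the area of $\Sigma$. In this section $P$ is a compact connected manifold with minimal boundary. By the maximum principle, a connected minimal hypersurface in $P$ is either a boundary component or lies in the interior.

\subsection{Notations for hypersurfaces}

To \emph{cut} $P$ along disjoint hypersurfaces is to take the metric completion of their complement. The \emph{sides} of a connected hypersurface $\Sigma$ are the boundary components lying over $\Sigma$ after cutting along it. Thus an interior two-sided hypersurface has two sides, a one-sided hypersurface has its double cover as its only side, and a component of $\bd P$ is its own side. Let $w(\Sigma)$ be the area of a side.

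\begin{lemma}[{\cite[Lemma 10]{So}, \cite[Lemma 2.13]{LW}}]\label{foliation}
A connected minimal hypersurface $\Sigma$ is a leaf of a smooth foliation of a neighborhood, in which the mean curvature of each leaf is either nowhere zero or identically zero. The normal speed of the foliation at $\Sigma$ is a first eigenfunction of the Jacobi operator of its sides.
\end{lemma}

So each side has a collar $\{0\le\rho<\rho_0\}$ foliated by the level sets of a function $\rho$. The side is \emph{contracting} (resp. \emph{expanding}) if, for $\rho_0$ small, the mean curvature vectors of all the leaves with $\rho>0$ point towards (resp. away from) $\Sigma$. If it is neither, then minimal leaves accumulate on it. Strictly stable sides are contracting, and contracting sides are stable.

The next lemma uses mean curvature flow as in \cite{So2}.

\begin{lemma}\label{first}
Let $\Sigma\subset\interior P$ be a connected two-sided minimal hypersurface with an expanding side. There is a connected open set $D\subset\interior P\setminus\Sigma$, containing an open collar of that side, with the following properties.
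\begin{itemize}
\item[(i)] $D$ misses every minimal hypersurface that is disjoint from $\Sigma$.
\item[(ii)] The boundary of the metric completion of $D$ consists of the given side and finitely many contracting sides of connected minimal hypersurfaces, of total area less than $|\Sigma|$. We say that these hypersurfaces \emph{bound} $D$.
\item[(iii)] If $B$ bounds $D$, then each connected minimal hypersurface disjoint from $\Sigma$ is equal to $B$ or disjoint from $B$.
\end{itemize}
\end{lemma}

\begin{proof}
Cut $P$ along $\Sigma$, keep the component $P'$ containing the given side, and remove a thin collar of that side. Let $K_t$ be the level set flow of the remaining region. Its moving boundary is strictly mean convex, and the other components of $\bd P'$ are fixed barriers. (To obtain a mean convex domain in the usual sense, double $P'$ across those components. Extend the metric smoothly to the second copy, keeping it unchanged near the mirror image of the collar.)

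By White's theorem \cite[Theorem 11.1]{W1}, the sets $K_t$ decrease to a set $K_\infty$ whose boundary is a finite, possibly empty, union of stable minimal hypersurfaces. For large $t$ the moving boundary is smooth, and it converges smoothly to them with one or two sheets. Its area decreases along the flow.

Let $D$ be the component of $\interior P'\setminus K_\infty$ containing the collar. The avoidance principle gives (i), and (iii) follows from (i) by the maximum principle. By (i), minimal leaves do not accumulate on a limit side from within $D$. Such a side is not expanding either: the moving boundary would violate the maximum principle at a point where $\rho$ attains its minimum on it. This proves (ii).
\end{proof}

A finite family of disjoint connected hypersurfaces in $\interior P$ has a connected \emph{dual graph}. Its vertices are the components of the complement, and its edges are the two-sided members of the family.

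\begin{lemma}\label{graph}
Suppose that all members of the family are minimal. Then every edge of a simple path from the vertex containing $S$ to the vertex containing $S'$ is a component of an $(S,S')$-separator.
\end{lemma}

\begin{proof}
Extend the path to a spanning tree and delete the given edge. The vertices split into two connected classes, and the edges joining the two classes form a separator.
\end{proof}

\subsection{Notations for geometric measure theory}

For an $n$-varifold $V$ we write $\|V\|$, $\mass(V)$ and $\spt V$ for its weight measure, mass and support. We say that $V$ \emph{respects} a connected hypersurface $B$ if $B$ is either disjoint from $\spt V$ or a connected component of $\spt V$.

For stationary integral varifolds in a closed manifold, we use the standard consequences of the monotonicity formula. The support has finitely many components, each with diameter bounded in terms of the mass and the local geometry. Also, varifold convergence implies Hausdorff convergence of supports.

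\begin{theorem}[{Maximum principle, \cite[Theorem 4]{W2}}]\label{mp}
Let $V$ be a stationary integral varifold supported in a smooth domain. Let $\Lambda$ be a boundary component whose mean curvature vector vanishes or points inward at each point. If $\spt V$ meets $\Lambda$, then $\Lambda$ is minimal and is a component of $\spt V$.
\end{theorem}

Looking at the maximum of $\rho$, we obtain the following consequence.
\begin{itemize}
\item[(MP)] A component of $\spt V$ that lies in a sufficiently thin neighborhood of a minimal hypersurface misses the open collar of each contracting side.
\end{itemize}

A \emph{phase flow} in a closed manifold is a family $(\mu_t,\chi_t)_{t\in\mb R}$, where $\mu_t$ is an integral Brakke flow of bounded mass, $\chi_t$ is a $\{\pm1\}$-valued function depending continuously on $t$ in $L^1$, and $|D\chi_t|\le2\mu_t$. In particular, $\chi$ is locally constant off the spacetime support of $\mu$. We recall three facts from \cite{I2}.
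\begin{itemize}
\item[(B1)] A sequence of integral Brakke flows of bounded mass has a subsequence converging at every time to an integral Brakke flow. Limits of points of the spacetime supports lie in the spacetime support of the limit.
\item[(B2)] If the support of a Brakke flow is initially disjoint from a smooth closed mean curvature flow, it remains so.
\item[(B3)] An integral Brakke flow of constant mass is the constant flow of a stationary integral varifold.
\end{itemize}

The mass of a phase flow is monotone and bounded. Hence for any $t_j\to+\infty$ (resp. $-\infty$), a subsequence of $(\mu_{t_j},\chi_{t_j})$ converges to a pair $(\|V\|,\chi)$ with $V$ stationary and integral. We call $(V,\chi)$ a \emph{forward} (resp. \emph{backward}) \emph{limit}.

\subsection{The Allen--Cahn equation}

Let $W(u)=\frac14(1-u^2)^2$ and $\gamma=\int_{-1}^1\sqrt{2W}$. The energy $E_\eps(u)$ is the total mass of the measure
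\[
\mu_{\eps,u}=\frac1\gamma\Big(\frac\eps2|\nabla u|^2+\frac{W(u)}{\eps}\Big)\,d\mathrm{vol}.
\]
It decreases along solutions of
\begin{equation}\label{ac}
\bd_tu=\Delta u-\eps^{-2}W'(u).
\end{equation}

\begin{theorem}\label{conv}
On a closed manifold, let $u_j$ solve \eqref{ac} for all $t\in\mb R$ with $\eps=\eps_j\to0$. Assume that $|u_j|\le1$ and that the energies are uniformly bounded. After passing to a subsequence, the following hold.
\begin{itemize}
\item[(i)] At every time, $(\mu_{\eps_j,u_j(t)},u_j(t))$ converges to a phase flow, weakly in the first entry and in $L^1$ in the second.
\item[(ii)] If the $u_j$ are independent of $t$ and have Morse index at most $I$, the limit is $(\|V\|,\chi)$, where $V$ is an integer combination of disjoint connected minimal hypersurfaces whose union has index at most $I$. The multiplicity is odd exactly on the components across which $\chi$ changes sign.
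\end{itemize}
\end{theorem}

Part (i) is due to Ilmanen \cite{I1} and Tonegawa \cite{To}. For the Riemannian setting see \cite{PP} and \cite[Section 2]{CG}, where it is used to connect minimal surfaces by flows. Part (ii) combines \cite{HT,TW,Gu,Ga}.

\section{Confined chains of minimal hypersurfaces}\label{chains}

Let $N$ be a compact connected manifold with boundary components $S_1,\dots,S_m$, $m\geq1$. Let $\mc B$ be a finite family of connected hypersurfaces in $\interior N$, which are allowed to intersect. Let $(g_\kappa)_{0\le\kappa\le1}$ be a smooth family of metrics on $N$ that agree at all points of $\bd N\cup\bigcup\mc B$. We assume that for $\kappa>0$ the $S_i$ and the members of $\mc B$ are minimal, with strictly stable sides. Put $s=\max_i|S_i|$, and fix $\kappa>0$ and an integer $p\ge1$.

\subsection{A manifold with long cylindrical ends}

Extend $g_\kappa$ slightly beyond $\bd N$. The outer side of $\bd N$ is contracting. Using its leaves and their orthogonal trajectories as coordinates, the metric there has the form $\varphi^2d\tau^2+h_\tau$ for $0\le\tau\le\tau_0$, and the volume element of $h_\tau$ has positive derivative for $\tau>0$. We normalize the first eigenfunction $\varphi|_{\tau=0}$ to have maximum $1$ on each $S_i$.

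Choose a smooth function $\theta$ with $\theta(\tau)=\tau$ near $0$, $\theta'>0$ on $[0,1)$, and $\theta=\tau_0$ on $[1,\infty)$. Let $\hat\varphi$ interpolate between $\varphi$ near $\tau=0$ and $1$ for $\tau\geq1$. For $L>2$ define
\[
\hat N=N\cup(\bd N\times[0,L]),\quad\text{with the metric }\hat\varphi^2d\tau^2+h_{\theta(\tau)}\text{ on the ends}.
\]
The mean curvature vectors of the slices point strictly towards $N$ for $0<\tau<1$, and the metric is a product for $\tau\ge1$. We take $\tau_0$ so small that each slice $S_i\times\{\tau\}$ has area at most $s+1/p$, and that the metrics on $\{\tau\le1\}\cup N$ are uniformly equivalent for all $\kappa$ and $p$.

We impose Neumann conditions on $\bd\hat N$. Functions and measures on $\hat N$ are regarded as reflection-invariant objects on its double, where the results of Section 2 apply. Masses and energies are half of those on the double. Since Dirichlet eigenvalues are larger than Neumann eigenvalues, a Neumann solution of index at most $p$ has index at most $2p$ on the double.

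The following sweepout is built from polynomials, as in \cite{Gt,GG,So}.

\begin{lemma}\label{sweep}
There is $C_0$, independent of $\kappa$, $p$ and $L$, such that for all small $\eps$ there is a continuous odd map $\mb S^p\to C^0(\hat N;[-1,1])$ on whose image $E_\eps\le ps+C_0-1$.
\end{lemma}

\begin{proof}
Triangulate $N$ and $\bd N\times[0,1]$ finely, independently of $\kappa$ and $p$. On each simplex, a fixed multiple $f$ of a coordinate function satisfies $|\nabla f|\le1$ and pushes the volume forward to a measure of density at most $s$. On each cylinder $S_i\times[1,L]$ let $f=\tau$. Add constants so that $f$ has disjoint ranges on different pieces. Then $f$ pushes the volume of $\hat N$ forward to a measure on $\mb R$ of density at most $s+1/p$.

For $\xi\in\mb S^p$ let $Q_\xi(y)=\sum_{k=0}^p\xi_ky^k$, let $Z_\xi\subset\mb C$ be its set of roots, and set
\[
d_\xi(y)=\sgn Q_\xi(y)\cdot\min\{1,\dist(y,Z_\xi)\},\qquad y\in\mb R.
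\]
This function is $1$-Lipschitz in $y$, odd in $\xi$, and jointly continuous. Let $q(y)=\tanh(y/\sqrt2)$. Then $q'^2=2W(q)$, $\int q'^2=\gamma$, and $q'$ decreases with $|y|$. So on each piece the energy density of $q(d_\xi(f)/\eps)$ is at most
\[
\frac1{\gamma\eps}\,q'\Big(\frac{d_\xi(f)}\eps\Big)^2\le\frac1{\gamma\eps}\Big[q'\Big(\frac1\eps\Big)^2+\sum_{z\in Z_\xi}q'\Big(\frac{f-\operatorname{Re}z}\eps\Big)^2\Big].
\]
The integral of the right side is at most $p(s+1/p)+o(1)$ as $\eps\to0$.

Finally, multiply by $\min\{1,\dist(\cdot,Y)/\eps\}$, where $Y$ is the union of the interfaces between the pieces. The product is Lipschitz, with gradient at most $2/\eps$. For small $\eps$, the $\eps$-neighborhood of $Y$ has volume at most $C\eps$, with $C$ independent of $\kappa,p,L$. So the energy increases by a bounded amount.
\end{proof}

From now on we put
\begin{equation}\label{budget}
A=ps+C_0 .
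\end{equation}

\subsection{States and flows}

A \emph{state} is a pair $x=(V,\chi)$, where $V$ is a stationary integral varifold on $\hat N$ with $\mass(V)\le A$, and $\chi$ is a $\{\pm1\}$-valued function with $|D\chi|\le2\|V\|$. The space $\mc X$ of states is compact, by the compactness theorems for integral varifolds and for $BV$ functions. A state is \emph{regular} if it has the form described in Theorem \ref{conv}(ii) with $I=2p$.

\begin{lemma}\label{gap}
If $L$ is large, there is $r>0$ with the following properties.
\begin{itemize}
\item[(i)] Every state respects each $S_i$, and its part in $\{\tau>0\}$ consists of slices with $\tau\ge1$.
\item[(ii)] If a state respects $B\in\mc B\cup\{S_1,\dots,S_m\}$, then its support misses the collar $\{0<\rho<2r\}$ of each side of $B$.
\item[(iii)] For each $B\in\mc B$, the set of states respecting $B$ is open and closed in $\mc X$.
\end{itemize}
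\end{lemma}

\begin{proof}
The components of $\spt V$ have diameter bounded independently of $L$. So for $L$ large, no component meets both $\{\tau=1\}$ and $\{\tau=L\}$. Suppose that a component enters one of the ends. Apply Theorem \ref{mp} at the maximum of $\tau$ on it in that end, or at the minimum if it meets $\{\tau=L\}$. It follows that the component is a slice with $\tau\ge1$. All other components lie in $N$, and Theorem \ref{mp} shows that each is some $S_i$ or lies in $\interior N$. This proves (i).

If (ii) fails for every $r$, there are states with components $C_j$ disjoint from $B$ such that $\dist(C_j,B)\to0$. Lift the corresponding varifolds to the manifold cut along $B$, and pass to a limit. The limit has connected support and meets a side of $B$. By Theorem \ref{mp}, the support equals that side. So for large $j$ the component $C_j$ lies in a thin contracting collar, contradicting (MP).

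By (ii) and (MP), a state respects $B$ if and only if its support misses the leaves $\{\rho=r\}$ on the sides of $B$. This is an open condition. It is equivalent to the closed condition that the bands $\{r/2<\rho<3r/2\}$ carry no mass.
\end{proof}

We fix $L$. We shrink $r$ so that disjoint members of $\mc B\cup\{S_1,\dots,S_m\}$ have disjoint collars. By strict stability we may also assume the following: the mean curvature flow of each leaf $\{\rho=r\}$ is smooth for all time, stays in $\{0<\rho\le r\}$, and converges smoothly to the corresponding side.

To a state $x=(V,\chi)$ we attach the following data.
\begin{itemize}
\item $\mc R(x)$ is the set of members of $\mc B$ that $V$ respects.
\item $F(x)=\|V\|\big(\interior N\setminus\bigcup\mc R(x)\big)$.
\item If $\Lambda$ is some $S_i$ or a side of a member of $\mc R(x)$, then $\sigma_\Lambda(x)\in\{\pm1\}$ is the constant value of $\chi$ on its collar $\{0<\rho<2r\}\subset N$.
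\end{itemize}
The \emph{type} of $x$ consists of $\mc R(x)$, the signs $\sigma_\Lambda(x)$, and the number $\mass(V)-F(x)$. This number is the mass carried by $\mc R(x)$, by $\bd N$ and by the slices. By Lemma \ref{gap} it is continuous in $x$, and by integrality it takes finitely many values. Hence the type is locally constant, and it divides $\mc X$ into finitely many disjoint compact sets $\mc X_i$.

\begin{definition}\label{order}
We write $x\succeq x'$ if the following conditions hold.
\begin{itemize}
\item[(D1)] $\mc R(x)\subset\mc R(x')$.
\item[(D2)] $F(x)-F(x')\ge\sum|S_i|$, where the sum runs over all $i$ with $\sigma_{S_i}(x)\ne\sigma_{S_i}(x')$. In particular $F(x)\ge F(x')$.
\item[(D3)] If $B\in\mc R(x)$ has a side $\Lambda$ with $\sigma_\Lambda(x)\neq\sigma_\Lambda(x')$, then $F(x)-F(x')\ge w(B)$.
\end{itemize}
\end{definition}

This relation is transitive. It holds whenever $x$ and $x'$ have the same type and the mass of $x$ is at least that of $x'$.

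\begin{lemma}\label{flow}
If $x$ is a backward limit and $x'$ a forward limit of a phase flow on $\hat N$ of mass at most $A$, then $x\succeq x'$.
\end{lemma}

\begin{proof}
Let $\mc H$ consist of the $S_i$, the members of $\mc R(x)$ that carry mass of $x$, and any one further member of $\mc R(x)$ if we wish. Since $x$ respects all of them, the members of $\mc H$ are pairwise disjoint. Below, $\Lambda$ runs over their sides in $N$.

Let $t_0$ be a very negative time in the sequence defining $x$. By (B1) and Lemma \ref{gap}, the support of the flow at time $t_0$ misses all the leaves $\{\rho=r\}$. Let $\Lambda_t$ be the mean curvature flow that starts from the leaf of $\Lambda$ at time $t_0$. Let $U_t$ be the region obtained from $N$ by removing $\bigcup\mc H$ and the closed collars between each $\Lambda$ and $\Lambda_t$. By (B2), the support never meets $\bd U_t$. Therefore:
\begin{itemize}
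\item the restriction of $\mu_t$ to $U_t$ is an integral Brakke flow, and $\mu_t(U_t)\le\mu_{t_0}(U_{t_0})$;
\item $\chi_t=\sigma_\Lambda(x)$ near $\Lambda_t$ for all $t\ge t_0$.
\end{itemize}
Moreover, $\mu_{t_0}(U_{t_0})\to F(x)$ as $t_0\to-\infty$.

Let $t_j\to\infty$ be the sequence defining $x'=(V',\chi')$. Lift the restricted flow to $N$ cut along $\mc H$. Along a subsequence of $t_j$, it converges to a stationary integral varifold. By Theorem \ref{mp}, each component of its support is a side or lies in the interior. The rest of $\mu_{t_j}$ in $N$ concentrates on $\bigcup\mc H$. Thus $x'$ respects every member of $\mc H$, which proves (D1). By Lemma \ref{gap}(ii),
\[
\lim_{j\to\infty}\mu_{t_j}(U_{t_0})=\|V'\|\big(\interior N\setminus\textstyle\bigcup\mc H\big)\ge F(x').
\]

Suppose now that $\sigma_\Lambda(x')\ne\sigma_\Lambda(x)$. For large $j$, the function $\chi_{t_j}$ takes opposite constant values near $\Lambda_{t_j}$ and near $\{\rho=r\}$. The field $\nabla\rho/|\nabla\rho|$ has nonnegative divergence in the collar. By the divergence theorem, the jump set of $\chi_{t_j}$ between these two hypersurfaces has area at least $|\Lambda|$. So this region has $\mu_{t_j}$-measure at least $|\Lambda|$. These regions are pairwise disjoint subsets of $U_{t_j}\setminus U_{t_0}$. Hence
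\[
\mu_{t_0}(U_{t_0})\ge F(x')+\sum_{\sigma_\Lambda(x)\ne\sigma_\Lambda(x')}|\Lambda| .
\]
Letting $t_0\to-\infty$ gives (D2) and (D3).
\end{proof}

\subsection{Min-max theory for chains}

A \emph{sign rule} is a function $\sigma:\mc X\to\{\pm1\}$ that depends only on the type and satisfies $\sigma(V,-\chi)=-\sigma(V,\chi)$.

\begin{theorem}\label{chain}
For every sign rule $\sigma$ there are regular states
\[
x_0\succeq x_1\succeq\dots\succeq x_p\qquad\text{with}\quad\sigma(x_k)=-\sigma(x_{k-1})\quad\text{for }1\le k\le p.
\]
\end{theorem}

\begin{proof}
Metrize the space of pairs consisting of a measure of mass at most $A$, with the weak topology, and an $L^1$ function. Do this so that changing the sign of the function is an isometry. We identify a function $u$ with the pair $(\mu_{\eps,u},u)$. Choose $\eta>0$ such that the sets $\mc X_i$ are more than $3\eta$ apart.

\medskip
\noindent{\bf Step 1.} {\it Perturb to a nondegenerate flow.}

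Fix a small $\eps$. For $\beta\in C^1(\hat N)$ close to $1$, consider the Neumann problem
\begin{equation}\label{pac}
\bd_tu=\Delta u-\eps^{-2}\beta W'(u).
\end{equation}
It is the gradient flow of the energy $E_{\eps,\beta}$ obtained by replacing $W$ with $\beta W$, and it commutes with $u\mapsto-u$. Its equilibria, and the orbits connecting them, satisfy $|u|\le1$.

For generic $\beta$, all nonzero equilibria are nondegenerate. This follows from the Sard--Smale theorem applied to $(u,\beta)\mapsto\eps^2\Delta u-\beta W'(u)$. Indeed, at an equilibrium $u\notin\{0,\pm1\}$, an element $\psi$ of the cokernel solves the linearized equation and satisfies $\psi W'(u)=0$. It vanishes on an open set, hence everywhere by unique continuation. At $u=\pm1$ the linearization in $u$ is already invertible.

Fix such a $\beta$. The set $\mc Z$ of equilibria with $E_{\eps,\beta}\le A-\frac12$ is compact and, for small $\eps$, does not contain $0$. So it is finite.

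By compactness, we can take $\beta$ so close to $1$ that two approximation properties hold.
\begin{itemize}
\item Each member of $\mc Z$ is $\eps^2$-close in $C^1$ to an equilibrium of \eqref{ac} whose index is no larger.
\item Each solution of \eqref{pac} defined for all times, with $|u|\le1$ and $E_{\eps,\beta}\le A-\frac12$, is $\eps^2$-close in $C^1$ for $|t|\le1/\eps$ to such a solution of \eqref{ac} with $E_\eps\le A$.
\end{itemize}
So Theorem \ref{conv} applies to the perturbed solutions. In particular, for small $\eps$ each $z\in\mc Z$ is within $\eta$ of a unique $\mc X_i$. It inherits a sign $\sigma(z)$, and $\sigma(-z)=-\sigma(z)$.

\medskip
\noindent{\bf Step 2.} {\it Find an alternating chain of equilibria.}

Write $z\rightsquigarrow z'$ if a finite, possibly empty, sequence of connecting orbits of \eqref{pac} leads from $z$ to $z'$.

Apply the flow for unit time to the map in Lemma \ref{sweep}. This gives a continuous odd map from $\mb S^p$ to $W^{1,n+2}(\hat N)$. The stable set of an equilibrium of index $k$ is a countable union of submanifolds of codimension $k$ \cite[Theorem 6.1.9]{He}. So a small odd perturbation of our map avoids the stable sets of all members of $\mc Z$ of index greater than $p$, and it still has $E_{\eps,\beta}\le A-\frac12$.

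The orbit of the image of each $\xi\in\mb S^p$ then converges to some $\omega(\xi)\in\mc Z$ of index at most $p$, and $\omega(-\xi)=-\omega(\xi)$. Since limits of gradient orbits are broken orbits,
\begin{equation}\label{usc}
\omega(\xi)\rightsquigarrow\omega(\xi')\qquad\text{for all $\xi'$ sufficiently close to $\xi$.}
\end{equation}

Let $h(\xi)$ be the largest number of sign changes along a chain $\omega(\xi)=z_0\rightsquigarrow z_1\rightsquigarrow\cdots$ of equilibria of index at most $p$. The function $h$ is even. By \eqref{usc}, $h(\xi')\le h(\xi)$ for $\xi'$ near $\xi$, with strict inequality if $\omega(\xi)$ and $\omega(\xi')$ have opposite signs. Hence the sets $K_k=\{h\ge k\}$ are closed, and $\sigma\circ\omega$ is continuous and odd on $K_k\setminus K_{k+1}$.

Recall that the genus of a compact symmetric set is the least $l$ for which it has a continuous odd map to $\mb S^{l-1}$. Genus is subadditive, and $K_{k+1}$ has a closed symmetric neighborhood of the same genus. The part of $K_k$ outside the interior of this neighborhood has genus at most one. So the genus of $K_k$ exceeds that of $K_{k+1}$ by at most one. Since $K_0=\mb S^p$ has genus $p+1$ by the Borsuk--Ulam theorem, $K_p$ is nonempty. We obtain equilibria $z_0\rightsquigarrow\dots\rightsquigarrow z_p$ of index at most $p$ with alternating signs.

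\medskip
\noindent{\bf Step 3.} {\it Pass to the limit.}

Let $\eps_j\to0$. By Theorem \ref{conv}(ii), a subsequence of these chains converges to regular states $x_0,\dots,x_p$ with alternating signs. It remains to show that if $z_j\rightsquigarrow z_j'$ converge to states $x$ and $x'$, then $x\succeq x'$.

Concatenate the integer time slices of very long pieces of the connecting orbits. This gives a sequence $(v_j(k))_{k\in\mb Z}$, equal to $z_j$ for very negative $k$ and to $z'_j$ for very positive $k$, along which $E_{\eps_j,\beta_j}$ does not increase. If the pieces are long enough, the terms around each junction are as close as we like to an equilibrium. By Step 1 and Theorem \ref{conv}(i), for any integers $k_j$, a subsequence of $v_j(k_j+\cdot)$ converges to the integer time slices of a phase flow of mass at most $A$.

Call $k$ \emph{calm} for $v_j$ if $v_j(k)$ and $v_j(k+1)$ are within $\eta$ of the same set $\mc X_i$. There are $T,\delta>0$ such that, for large $j$, the energy drops by at least $\delta$ on $[k-T,k+T]$ whenever $k$ is not calm. Otherwise, a diagonal sequence centered at non-calm indices would converge to a phase flow of constant mass. By (B3) this flow is a constant state, so those indices would be calm after all. Consequently, the number of non-calm indices is bounded independently of $j$.

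After passing to a subsequence, the non-calm indices form a fixed number $J$ of clusters of bounded length whose mutual distances tend to infinity. Centering at the $l$-th cluster gives a phase flow. Choose a backward limit $y_l^-$ and a forward limit $y_l^+$ along integer times. By Lemma \ref{flow}, $y_l^-\succeq y_l^+$.

Between consecutive clusters, $v_j$ stays within $\eta$ of a single $\mc X_i$ and the energy does not increase. So $y_l^+$ and $y_{l+1}^-$ have the same type, and the first has at least as much mass as the second. Thus $y_l^+\succeq y_{l+1}^-$. In the same way $x\succeq y_1^-$ and $y_J^+\succeq x'$, or directly $x\succeq x'$ if $J=0$. Transitivity completes the proof.
\end{proof}

\section{Proof of Main Theorem}

\subsection{Cutting constructions}\label{cutting}

Let $(P,g)$, $S$ and $S'$ be as in Theorem \ref{sep}, and put $s=|S|$. Throughout this subsection we assume that there are only finitely many $(S,S')$-separators. Let $\mc F$ be the finite set of their components.

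A minimal leaf close to a member of $\mc F$ could replace it in a separator, and a minimal leaf close to $S$ or $S'$ is itself a separator. So each side of each member of $\mc F$ is contracting or expanding. The same holds for $S$ and $S'$, and these two are contracting because they are locally area-minimizing.

Apply Lemma \ref{first} to every expanding side of every member of $\mc F$. Let $\mc A$ be the finite set consisting of
\begin{itemize}
\item the hypersurfaces that bound the resulting regions $D$,
\item the members of $\mc F$ that have a contracting side,
\item the components of $\bd P$.
\end{itemize}
All members of $\mc A$ have stable sides, and each interior member has at least one contracting side.

Among the interior members $B\in\mc A$ with $w(B)\le s$, choose a maximal pairwise disjoint family $\mc C$. Cut $P$ along $\mc C$, and let $N$ be the component containing $S$. Every component of $\bd N$ has area at most $s$. Let $\mc B$ be the set of members of $\mc A$ contained in $\interior N$. By maximality,
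\begin{equation}\label{large}
w(B)>s\qquad\text{for all }B\in\mc B.
\end{equation}

Choose a simple path in the dual graph of $\mc C$ from $N$ to the vertex containing $S'$. If it has no edges, let $S''=S'$. Otherwise, let $S''\subset\bd N$ be the side of its first edge. This edge belongs to $\mc F$ by Lemma \ref{graph}. In both cases $S''\ne S$.

\begin{lemma}\label{core}
\begin{itemize}
\item[(i)] If a finite family of disjoint connected minimal hypersurfaces in $\interior N$ separates $S$ from $S''$ in $N$, then one of them belongs to $\mc F$.
\item[(ii)] The boundary component $S''$ is contracting.
\item[(iii)] Each $\Sigma\in\mc F$ contained in $\interior N$ satisfies one of the following.
\begin{itemize}
\item[(a)] There is $B\in\mc B$ such that $\Sigma$, and every connected minimal hypersurface disjoint from $\Sigma$, is equal to $B$ or disjoint from $B$.
\item[(b)] $|\Sigma|>s$, every minimal hypersurface in $\interior N$ meets $\Sigma$, and all components of $\bd N$ are contracting.
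\end{itemize}
\end{itemize}
\end{lemma}

\begin{proof}
(i) In the dual graph of the given family in $N$, a simple path from $S$ to $S''$ has at least one edge. Follow it by the path chosen above. The result is a simple path in the dual graph of the union of this family with $\mc C$, so Lemma \ref{graph} applies.

For the other parts, let $D$ be the region of Lemma \ref{first} for an expanding side of some $\Sigma\in\mc F$. Suppose that $\Sigma\subset\interior N$, or that $\Sigma\in\mc C$ and the side is a component of $\bd N$. By Lemma \ref{first}(i), $D\subset\interior N$. By Lemma \ref{first}(iii), each hypersurface bounding $D$ either belongs to $\mc B$ or lies under a component of $\bd N$.

(ii) We may assume that $S''$ is a side of $\Sigma\in\mc F\cap\mc C$, so $|\Sigma|\le s$. Suppose that it is expanding. The hypersurfaces bounding its region $D$ have $w<s$, so by \eqref{large} none belongs to $\mc B$. Hence $D=\interior N$. Then $S$ is one of the contracting sides in Lemma \ref{first}(ii), and $s<|\Sigma|$. This is a contradiction.

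(iii) If $\Sigma$ has a contracting side, take $B=\Sigma$. Otherwise both sides are expanding, with regions $D_+$ and $D_-$. If some $B\in\mc B$ bounds one of them, then $B$ is disjoint from $\Sigma$, and (a) follows from Lemma \ref{first}(iii). If not, $D_+\cup\Sigma\cup D_-$ is open and closed in $\interior N$, hence equal to it. Then (b) follows from parts (i) and (ii) of Lemma \ref{first}.
\end{proof}

Next we make the members of $\mc A$ strictly stable. Two distinct connected minimal hypersurfaces meet in a nowhere dense subset of each. So we can choose disjoint small balls $O_B$, for $B\in\mc A$, such that $O_B$ is centered on $B$ and its closure misses the other members. On $O_B$ let $\phi=\zeta\rho^2$, where $\rho$ is the parameter of the foliation around $B$. Here $\zeta\ge0$ is compactly supported in $O_B$, positive at the center, and constant along the orthogonal trajectories of the foliation near $B$. Extend $\phi$ by zero, and set
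\[
g_\kappa=e^{2\kappa\phi}g,\qquad 0\le\kappa\le1.
\]

Both $\phi$ and $d\phi$ vanish on each $B\in\mc A$. So $B$ stays minimal and keeps its area. The second variation of a side, evaluated on a function $f$, increases by $n\kappa\int(\bd_\nu^2\phi)f^2$. Since $\bd_\nu^2\phi$ is nonnegative and not identically zero, the sides are strictly stable for $\kappa>0$. Thus $N$, $\mc B$ and $g_\kappa$ satisfy the assumptions of Section \ref{chains}.

The mean curvature of a leaf becomes $e^{-\kappa\phi}(H+n\kappa\,\bd_\nu\phi)$, and $\bd_\nu\phi\ge0$ in a thin collar. So each $g$-contracting side of a member of $\mc A$ has a collar, \emph{independent of $\kappa$}, in which it is contracting for all $g_\kappa$.

Define
\[
\mc O=\{(2k+1)|\Sigma|:\ k\in\mb Z_{\ge0},\ \Sigma\in\mc F,\ |\Sigma|>s\}.
\]

\begin{lemma}\label{odd}
Given $A,I,c>0$, the following holds for all small $\kappa>0$. Let $V$ be a positive integer combination of disjoint connected $g_\kappa$-minimal hypersurfaces in $\interior N$, with mass at most $A$ and with support of index at most $I$. Suppose that every generic path in $N$ from $S$ to $S''$ meets $V$ an odd number of times, counted with multiplicity. Then either $V$ respects a member of $\mc B$, or $\dist(\mass(V),\mc O)<c$.
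\end{lemma}

\begin{proof}
Suppose that $V_j$ are counterexamples with $\kappa_j\to0$. We use Sharp's compactness theorem \cite[Theorems 2.3 and A.6]{Sh}. A subsequence converges to an integer combination $V_\infty$ of disjoint connected $g$-minimal hypersurfaces in $N$, which may include components of $\bd N$. The convergence is smooth, with multiplicity, away from finitely many points. Each component of $V_j$ converges in Hausdorff distance to a component of $V_\infty$.

By (MP) in the fixed collars, no contracting component of $\bd N$ occurs in $V_\infty$. In particular $S$ and $S''$ do not occur, by Lemma \ref{core}(ii). So a generic path from $S$ to $S''$ through $\interior N$ meets $V_\infty$ an odd number of times. The interior components of $V_\infty$ therefore separate $S$ from $S''$. By Lemma \ref{core}(i), one of them is some $\Sigma\in\mc F$.

If $\Sigma$ satisfies (b), then $V_\infty$ is a multiple of $\Sigma$, and the multiple is odd. So $\mass(V_j)$ converges to a point of $\mc O$, a contradiction.

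If $\Sigma$ satisfies (a), each component of $V_j$ converges either to $B$ or to a hypersurface disjoint from $B$. A component converging to $B$ cannot enter the fixed collar of a contracting side of $B$, by (MP). By the maximum principle, it is then equal to $B$ or disjoint from $B$. So $V_j$ respects $B$ for large $j$, again a contradiction.
\end{proof}

\subsection{Main theorems}

\begin{proof}[Proof of Theorem \ref{sep}]
Suppose that there are finitely many separators, and use the objects constructed in Section \ref{cutting}.

\medskip
\noindent{\bf Step 1.} {\it Choose the constants.}

By \eqref{large} and the finiteness of $\mc F$, there is $c>0$ such that
\[
c\le|S''|,\qquad w(B)\ge s+c\ \text{ for all }B\in\mc B,
\]
and such that $|\Sigma|>s+3c$ for all $\Sigma\in\mc F$ with $|\Sigma|>s$. With $C_0$ from Lemma \ref{sweep}, set
\[
b=\#\mc B,\qquad C_1=C_0+bs,\qquad K=b+\lceil C_1/c\rceil.
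\]

By Dirichlet's theorem on simultaneous approximation, there are arbitrarily large numbers $R$ within $c$ of an even multiple of each of the finitely many areas $|\Sigma|>s$, $\Sigma\in\mc F$. Any such $R$ satisfies
\begin{equation}\label{far}
\dist(R,\mc O)>s+2c.
\end{equation}
Choose $R_0<\dots<R_K$ satisfying \eqref{far}, with $R_0>C_1$ and $R_{l+1}-R_l>s+C_1$. Then choose $p$ with $(p-b)s>R_K$. Finally, choose $\kappa>0$ so small that Lemma \ref{odd} holds with $A=ps+C_0$ and $I=2p$. This order of choices is possible because $C_0$ depends on neither $p$ nor $\kappa$.

\medskip
\noindent{\bf Step 2.} {\it Construct a chain.}

Order the members of $\mc B$ and select a side of each. Define a sign rule as follows. If $\mc R(x)=\emptyset$, let $\sigma(x)=\sigma_S(x)$. Otherwise let $\sigma(x)=\sigma_\Lambda(x)$, where $\Lambda$ is the selected side of the first member of $\mc R(x)$.

Let $x_0\succeq\dots\succeq x_p$ be the chain given by Theorem \ref{chain}, and put
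\[
d_k=F(x_{k-1})-F(x_k)\ge0.
\]
By (D1), the set $\mc R$ changes at no more than $b$ steps. At each remaining step $d_k\geq s$: if $\mc R$ is empty this follows from (D2), and if $\mc R$ is nonempty then $d_k\ge s+c$ by (D3). Since $0\le F\le ps+C_0$, we conclude that
\begin{equation}\label{excess}
F(x_0)\ge(p-b)s,\qquad F(x_p)\le C_1,\qquad\sum_{k=1}^p(d_k-s)^+\le C_1 .
\end{equation}

Call the $k$-th step \emph{ordinary} if $\mc R(x_{k-1})=\mc R(x_k)=\emptyset$ and $d_k<s+c$. At any other step, either $\mc R$ changes or $d_k\ge s+c$. By \eqref{excess}, at most $K$ steps are not ordinary.

\begin{claim}\label{claim}
If the $k$-th step is ordinary, then $F(x_{k-1})$ or $F(x_k)$ is within $c$ of $\mc O$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim}]
The sign $\sigma_S$ changes at this step. The sign $\sigma_{S''}$ does not, since otherwise (D2) would give $d_k\ge s+|S''|\ge s+c$. So one endpoint $x=(V,\chi)$ of the step has $\sigma_S(x)\ne\sigma_{S''}(x)$.

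The state $x$ is regular, so $\chi$ changes sign exactly across the components of odd multiplicity. Therefore every generic path from $S$ to $S''$ meets the restriction of $V$ to $\interior N$ an odd number of times. This restriction has mass $F(x)$ and respects no member of $\mc B$. The claim follows from Lemma \ref{odd}.
\end{proof}

\noindent{\bf Step 3.} {\it Derive a contradiction.}

By \eqref{excess}, for each $0\le l\le K$ there is $k$ with $F(x_k)\le R_l<F(x_{k-1})$. Different values of $l$ give different values of $k$, because $d_k\le s+C_1$. So one of these $K+1$ steps is ordinary. At both of its endpoints, $F$ is within $s+c$ of the corresponding $R_l$. By Claim \ref{claim}, $\dist(R_l,\mc O)<s+2c$. This contradicts \eqref{far}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\alpha\ne0$. An area-minimizing integral cycle in $\alpha$ exists and is supported on finitely many disjoint connected minimal hypersurfaces, each of which is locally area-minimizing \cite{Fe}. Choose a spanning tree of their dual graph. The edges outside the tree have connected complement in $M$, and they generate the same subgroup of $H_n(M;\mb Z)$ as all the edges. Express $\alpha$ in terms of them and discard those with coefficient zero. This gives a non-separating minimal realization
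\[
\alpha=\sum_{i=1}^km_i[T_i]
\]
with every $T_i$ locally area-minimizing. Label the components so that $T_1$ has the largest area.

Cut $M$ along all the $T_i$ to obtain a connected manifold $P$, and let $S,S'$ be the two sides of $T_1$. Theorem \ref{sep} gives infinitely many separators $\Gamma$. Consider the boundary of the component of $P\setminus\Gamma$ containing $S$. With a suitable orientation of $\Gamma$, it gives
\begin{equation}\label{relation}
[\Gamma]=[T_1]+\sum_{i\ge2}e_i[T_i],\qquad e_i\in\{0,\pm1\}.
\end{equation}
Hence
\[
\alpha=m_1[\Gamma]+\sum_{i\ge2}(m_i-m_1e_i)[T_i].
\]
The complement of $\Gamma\cup\bigcup_{i\ge2}T_i$ in $M$ is connected, because the two components of $P\setminus\Gamma$ are joined across $T_1$. After discarding zero terms and adjusting orientations, we have a non-separating minimal realization of $\alpha$. Its support meets $\interior P$ exactly in $\Gamma$, so distinct separators give distinct realizations.
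\end{proof}

\begin{proof}[Proof of Corollary \ref{connected}]
A non-separating realization with $k$ components defines a map from $M$ to a wedge of $k$ circles, by collapsing the complement of their tubular neighborhoods. This map is surjective on fundamental groups, and $\alpha$ factors through it. By hypothesis, $k=1$. Since $\alpha$ is primitive, the multiplicity is one. Now apply Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mod2}]
Let $\bar\alpha\neq0$ be the reduction of an integral class $\alpha$. In the realization $\sum m_iT_i$ constructed above, keep only the components with $m_i$ odd, and relabel them so that $T_1$ is the largest. Their union represents $\bar\alpha$ and has connected complement. Cutting along them, we again obtain infinitely many $\Gamma$ satisfying \eqref{relation}. The embedded minimal hypersurfaces
\[
\Gamma\cup\bigcup_{i\ge2,\ e_i=0}T_i\qquad\text{and}\qquad\Gamma\cup T_1\cup\bigcup_{i\ge2,\ e_i\ne0}T_i
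\]
represent $\bar\alpha$ and $0$, respectively. If $b_1(M)>0$, some integral class has nonzero reduction, so the first assertion follows.

If $H_1(M;\mb Z)$ has no $2$-torsion, every class in $H_n(M;\mb Z_2)$ has an integral lift. The only remaining case is $b_1(M)=0$. Then $H_n(M;\mb Z_2)=0$, and the assertion is Song's theorem \cite{So}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{psc}]
Let the scalar curvature be at least $R_*>0$, and let $\Gamma$ be a connected minimal surface with $[\Gamma]\neq0$. Cut $M$ along $\Gamma$, and minimize area among the boundaries that separate its two sides. The minimizer $T$ is a two-sided stable minimal surface, of multiplicity one, and is homologous to $\Gamma$.

If $T$ contains a side of $\Gamma$, then it equals that side. Otherwise its complement in the cut manifold has exactly two components, since a component containing neither side could be absorbed to decrease the area. In both cases $M\setminus T$ is connected, so $T$ has at most $b_1(M)$ components.

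The stability inequality with a constant test function and the Gauss--Bonnet theorem bound the area of each component by $8\pi/R_*$, as in \cite{SY}. Thus $[\Gamma]$ has a representative of mass at most $8\pi b_1(M)/R_*$. Only finitely many integral classes have this property.
\end{proof}

\end{document}
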